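\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\He}{\mathbb H^1}
\newcommand{\nh}{\nabla_H}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\A}{\mathscr A}
\newcommand{\E}{\mathscr E}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\osc}{osc}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[The vertical derivative of $p$-harmonic functions]{The vertical derivative of $p$-harmonic functions in the Heisenberg group: a threshold at $p=3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

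\begin{abstract}
For $2\le p<\infty$ we prove that all $p$-harmonic functions in the first Heisenberg group have a H\"older continuous Euclidean gradient if and only if $p<3$. The counterexample for $p\ge3$ also shows that, at a characteristic point of a real-analytic domain, the quotient of two positive solutions vanishing on the boundary need not be H\"older continuous. It is found by converting the equation into a Euclidean $p$-Laplace equation whose fractional dimension depends on $p$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{S:intro}

In 1968 N. Ural'tseva \cite{U} discovered that, for $p\ge2$, the weak solutions of $\dv(|\nabla f|^{p-2}\nabla f)=0$ have H\"older continuous first derivatives, even though the equation degenerates at their critical points; see also \cite{DB}, \cite{To}. In the Heisenberg group the analogous equation is built from two vector fields in a space of dimension three, and her theorem splits into two questions. The first concerns the two derivatives which appear in the equation, and it has been answered affirmatively. The second concerns the derivative which does not appear. We show that its answer depends on $p$.

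Let $\He=\R^2\times\R$, with points $\zeta=(z,t)$, $z=(x,y)$, and group law $\zeta\circ\zeta'=(z+z',t+t'+\frac12(xy'-yx'))$. The vector fields
\[
X=\p_x-\frac y2\,\p_t,\qquad Y=\p_y+\frac x2\,\p_t,\qquad T=[X,Y]=\p_t
\]
are left-invariant, and we write $\nh f=(Xf,Yf)$ and $\dv_HG=XG_1+YG_2$. We use the homogeneous norm $\|\zeta\|=\max\{|z|,|t|^{1/2}\}$, which satisfies the triangle inequality, and its balls $B_r=\{\|\zeta\|<r\}$. A function is $p$-\emph{harmonic} if it belongs to the horizontal Sobolev space $W^{1,p}_{H,\mathrm{loc}}$ and is a weak solution of the case $\delta=0$ of
\begin{equation}\label{eq}
\dv_H\big(U^{p-2}\,\nh f\big)=0,\qquad U=(\delta^2+|\nh f|^2)^{1/2}.
\end{equation}
After the works of Capogna \cite{C}, Domokos \cite{Do}, Manfredi and Mingione \cite{MM}, and Mingione, Zatorska-Goldstein and Zhong \cite{MZZ}, the regularity of the horizontal gradient was settled by Zhong \cite{Z} and by Mukherjee and Zhong \cite{MZ}; see also \cite{R}.

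\medskip

\noindent\textbf{Theorem A.} \emph{Let $1<p<\infty$, $\delta\ge0$, and let $f$ be a weak solution of \eqref{eq} in $B_{2r}$. There exist $C>0$ and $\alpha\in(0,1)$, depending only on $p$, such that for $\zeta,\zeta'\in B_r$
\[
U(\zeta)\le C\Big(r^{-4}\int_{B_{2r}}U^p\Big)^{1/p},\qquad
|\nh f(\zeta)-\nh f(\zeta')|\le C\Big(\frac{\|\zeta^{-1}\circ\zeta'\|}{r}\Big)^{\alpha}\sup_{B_{2r}}U.
\]
If $\delta>0$, then $f\in C^\infty$.}

\medskip

Much less is known about the vertical derivative $Tf$ when $\delta=0$. The available results give its integrability. For instance, $Tf\in L^q_{\mathrm{loc}}$ for every $q<\infty$ when $2\le p<4$, see \cite{MZZ}. To the best of our knowledge the following question has remained open for every $p\neq2$.

\medskip

\noindent\textbf{Problem 1:} \emph{Is the vertical derivative of a $p$-harmonic function locally H\"older continuous? Equivalently, in view of Theorem A, are $p$-harmonic functions locally of class $C^{1,\gamma}$ in the Euclidean sense?}

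\medskip

There is a companion question at the boundary. Lewis and Nystr\"om \cite{LN} proved that, in a Euclidean Lipschitz domain, the quotient of two positive $p$-harmonic functions vanishing on a portion of the boundary is H\"older continuous up to that portion. In the Heisenberg group the theory for $p=2$ covers characteristic points \cite{CG}, whereas for $p\ne2$ the comparison theorems of Garofalo and Phuc \cite{GP} and of Nystr\"om \cite{N} stay away from them.

\medskip

\noindent\textbf{Problem 2:} \emph{In a smooth domain of $\He$, is such a quotient H\"older continuous up to the characteristic points of the boundary?}

\medskip

Our approach originates in an idea which Garofalo and Vassilev used for overdetermined problems, see \cite[Proposition 2.6 and Remark 2.7]{GV}.

\medskip

\noindent\textbf{Theorem B.} \emph{In a group of Heisenberg type with coordinates $(z,\sigma)\in\R^m\times\R^k$, let $f=g(\xi,\sigma)$, where $\xi=|z|^2/4$. Then the horizontal $p$-Laplacian of $f$ equals
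\[
\xi^{p/2}\Big(\dv(|\nabla g|^{p-2}\nabla g)+\frac{m+p-2}{2\xi}\,|\nabla g|^{p-2}g_\xi\Big).
\]}

\medskip

The operator in parentheses is the Euclidean $p$-Laplacian on axially symmetric functions, in a space where the axis has the fractional codimension $(m+p)/2$. We exploit the dependence of this number on $p$ in the case $m=k=1$. No group of Heisenberg type has $m=1$, but that case occurs inside $\He$. Indeed, set
\begin{equation}\label{var}
\xi=\frac{y|y|}2,\qquad \tau=t-\frac{xy}2.
\end{equation}
A function $f=g(\xi,\tau)$ is $p$-harmonic when
\begin{equation}\label{euc}
\dv\big(|\xi|^a|\nabla g|^{p-2}\nabla g\big)=0,\qquad\text{with }\ a=\frac{p-1}2.
\end{equation}
The half-planes $\xi>0$ and $\xi<0$ thus represent two Euclidean spaces, glued along an axis of codimension $(p+1)/2$. Since $(p+1)/2<p$, the axis has positive $p$-capacity. However, near the solution $g=\tau$ the equation is approximately linear, and the $2$-capacity of the axis vanishes as soon as $(p+1)/2\ge2$, that is, for $p\ge3$. In this range the two sides interact only through nonlinear terms, and a small difference between their slopes in $\tau$ survives across a very large number of scales. This leads to our first result.

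\begin{theorem}\label{T:neg}
Let $3\le p<\infty$. There exist a $p$-harmonic function $f$ in a neighbourhood of the identity of $\He$ and constants $c,C>0$ with the following properties. The function $f$ is continuous, it is $C^1$ off the plane $\{y=0\}$, it satisfies $\tau\le f\le2\tau$ where $\tau\ge0$, and for all small $r>0$
\begin{equation}\label{rate}
\osc_{B_r\setminus\{y=0\}}Tf\ \ge\ \osc_{B_r\cap\{\tau>0\}}\frac f\tau\ \ge\
\begin{cases}
\exp\big(-C\sqrt{\log(1/r)}\,\big),& p=3,\\[2pt]
c\,\big(\log(1/r)\big)^{-2/(p-3)},& 3<p\le5,\\[2pt]
c\,\big(\log(1/r)\big)^{-1},& p\ge5.
\end{cases}
\end{equation}
\end{theorem}

Since $\tau$ is $p$-harmonic and $\{\tau>0\}$ is a real-analytic domain, both problems have a negative answer for every $p\ge3$. This range includes the conformal exponent $p=4$. For $p\ge5$ the modulus of continuity of $Tf$ is not even Dini.

Our second result shows that the threshold found in this symmetric model is the true one for Problem 1. No symmetry is assumed in it.

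\begin{theorem}\label{T:pos}
Let $2\le p<3$. There exist $C>0$ and $\gamma\in(0,1)$, depending only on $p$, such that if $f$ is $p$-harmonic in $B_{4r}$, then $Tf$ is continuous and, for $0<s\le r$,
\begin{equation}\label{est}
\sup_{B_r}|Tf|+\Big(\frac rs\Big)^\gamma\osc_{B_s}Tf\le\frac Cr\Big(r^{-4}\int_{B_{4r}}|\nh f|^p\Big)^{1/p}.
\end{equation}
In particular, $f$ is locally of class $C^{1,\gamma'}$ in the Euclidean sense, for some $\gamma'>0$.
\end{theorem}

In the model above, the two sides communicate at the linear level exactly when the reciprocal of the weight $|\nh\tau|^{p-2}=|y|^{p-2}$ is locally integrable. The main point in Theorem \ref{T:pos} is that, for $p<3$, the same integrability holds for \emph{every} solution on the set where $Tf$ is not small. This is the content of Proposition \ref{P:hardy} below.

The counterexample extends to other groups, and in higher step it reaches every $p>2$.

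\begin{proposition}\label{P:other}
In each of the following cases the Carnot group $\mathbb G$ carries a $p$-harmonic function, defined near the identity, which is not $C^{1,\gamma}$ near the identity for any $\gamma>0$:
\begin{itemize}
\item[(i)] $3\le p<\infty$, and $\mathbb G$ has a graded homomorphism onto $\He$;
\item[(ii)] $2+\frac1n\le p<\infty$, and $\mathbb G$ is the model filiform group of step $n+1$.
\end{itemize}
\end{proposition}

We do not decide Problem 1 for $1<p<2$ or in the higher Heisenberg groups, nor Problem 2 for $p<3$. We also do not claim that the rates in \eqref{rate} are optimal.

Several other ideas that we use are not ours. The quotient of $\He$ described by $(y,\tau)$ is the Grushin plane, and the substitution $\xi=y|y|/2$ is familiar there, see \cite{AB}, \cite{MoMo}. Second derivative estimates based on the divergence structure of a determinant come from the planar theory \cite{KZZ}; for the Heisenberg group compare \cite{LPZ}. Damascelli and Sciunzi \cite{DS} derived the integrability of negative powers of the gradient from a non-vanishing right-hand side, a role played here by the commutator $Tf$. The iteration in Section \ref{S:pos} is De Giorgi's, organised in two alternatives as in \cite{DB}.

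Theorem \ref{T:neg} and Proposition \ref{P:other} are proved in Section \ref{S:neg}, as consequences of a Euclidean result established in Section \ref{S:frac}. Sections \ref{S:id} and \ref{S:pos} contain the proof of Theorem \ref{T:pos}. The standard theorems on which we rely are stated in Section \ref{S:app}.

\section{Some preparatory results}\label{S:prelim}

In this section and the next we work in the plane $(\xi,\tau)$, and we consider \eqref{euc} for arbitrary $p>2$ and $1\le a<p-1$. Weak solutions are understood in the Sobolev space $H^{1,p}$ with weight $|\xi|^a$, as in Theorem C of Section \ref{S:app}. We write $\A(\eta)=|\eta|^{p-2}\eta$. The letters $c,C$ denote positive constants which, unless otherwise indicated, depend only on $p$ and $a$. We begin with the version of Theorem B that we need.

\begin{proposition}\label{P:lift}
Let $g$ be a continuous weak solution of \eqref{euc} with $a=(p-1)/2$. Then $f=g(\xi,\tau)$, with $\xi,\tau$ as in \eqref{var}, is $p$-harmonic.
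\end{proposition}

\begin{proof}
The change of variables $(x,y,t)\mapsto(x,y,\tau)$ has Jacobian one, and it gives $X=\p_x-y\p_\tau$, $Y=\p_y$. Hence
\[
\nh f=(-yg_\tau,|y|g_\xi),\qquad |\nh f|=|y||\nabla g|,\qquad |y|^p\,dy=2^a|\xi|^a\,d\xi.
\]
Mollifying $g$, we see that $f\in W^{1,p}_{H,\mathrm{loc}}$. Given a test function $\vf$, let $\bar\vf=\int\vf\,dx$, regarded as a function of $(\xi,\tau)$. Since $\nh f$ does not depend on $x$,
\[
\int\langle\A(\nh f),\nh\vf\rangle=2^a\int|\xi|^a\langle\A(\nabla g),\nabla\bar\vf\rangle\,d\xi\,d\tau.
\]
The right-hand side vanishes because $\bar\vf$ is an admissible test function. Indeed, it is the limit in $H^{1,p}$ of the Lipschitz functions of $(\xi,\tau)$ obtained by replacing $y$ with $\operatorname{sgn}(y)(|y|-\ve)_+$.
\end{proof}

Let $\mathbf e=(0,1)$, $\ell\in[1,2]$, and $\mathscr B(\eta)=\A(\ell\mathbf e+\eta)-\A(\ell\mathbf e)$. Since $p>2$, we have the elementary inequalities
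\begin{equation}\label{B}
\begin{gathered}
\langle\mathscr B(\eta),\eta\rangle\ge c(|\eta|^2+|\eta|^p),\qquad|\mathscr B(\eta)|\le C(|\eta|+|\eta|^{p-1}),\\
\big|\mathscr B(\eta)-\ell^{p-2}(\eta_1,(p-1)\eta_2)\big|\le C(|\eta|^2+|\eta|^p).
\end{gathered}
\end{equation}
The linearisation of \eqref{euc} at $\ell\tau$ is therefore governed by
\[
L=\p_{\xi\xi}+\frac a\xi\,\p_\xi+(p-1)\p_{\tau\tau}.
\]
We set $\varrho=(\xi^2+\tau^2/(p-1))^{1/2}$ and $E_r=\{\varrho<r\}$. We fix a non-negative $\beta\in C_0^\infty((0,1))$, not identically zero, and define
\[
q_\pm(r)=q_\pm[g](r)=\int_{\pm\xi>0}g\,\tau\,\beta(\varrho/r)\,|\xi|^a\Big/\int_{\pm\xi>0}\tau^2\,\beta(\varrho/r)\,|\xi|^a.
\]
These are weighted averages of $g/\tau$ over the two halves of $E_r$.

\begin{lemma}\label{L:lin}
Let $V$ be a continuous function on $E_1\cap\{\xi>0\}$, odd in $\tau$, with $|V|\le|\tau|$. Assume that $\int_{\xi>0}V\,L\vf\,\xi^a=0$ for every $\vf\in C_0^\infty(E_1)$ which is even in $\xi$. Then $q=q_+[V](1)$ satisfies $|V/\tau-q|\le C\varrho^2$ in $E_{1/2}\cap\{\xi>0,\ \tau\neq0\}$.
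\end{lemma}

\begin{proof}
Write $\xi=\varrho\sin\vartheta$, $\tau=\sqrt{p-1}\,\varrho\cos\vartheta$. Let $P_k(\cos\vartheta)$ be the Gegenbauer polynomials, orthonormal for the measure $\sin^a\vartheta\,d\vartheta$ on $(0,\pi)$. Testing with products of a function of $\varrho$ and $P_k(\cos\vartheta)$, we find that the $k$-th coefficient $V_k(\varrho)$ of $V$ solves
\[
V_k''+\frac{a+1}\varrho V_k'=\frac{k(k+a)}{\varrho^2}V_k.
\]
Being bounded, it equals $c_k\varrho^k$ with $|c_k|\le C$, and $c_k=0$ for even $k$. For odd $k$ we have $|P_k(s)/s|\le\sup_{[-1,1]}|P_k'|$, which grows polynomially in $k$. The terms with $k\ge3$ thus contribute $O(\varrho^2)$ to $V/\tau$ in $E_{1/2}$. By orthogonality, the term with $k=1$ is $q\tau$.
\end{proof}

\section{Slow decay in fractional dimension}\label{S:frac}

Let $\mathscr S$ be the class of continuous weak solutions $g$ of \eqref{euc} in $E_1$ which are odd in $\tau$ and satisfy $1\le g/\tau\le2$ for $\tau\ne0$. For $g\in\mathscr S$ and $0<r\le1$ we introduce the \emph{oscillation} and the \emph{jump}
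\[
\om(r)=\osc_{E_r\cap\{\tau>0\}}\frac g\tau,\qquad j(r)=q_+(r)-q_-(r).
\]
Then $\om$ is non-decreasing and $|j|\le\om$. The class $\mathscr S$ is invariant under $g\mapsto g(r\,\cdot)/r$. We put $\kappa=\min\{a-1,1\}$ and
\[
\Theta(s)=s^\kappa\quad\text{if }a>1,\qquad\qquad\Theta(s)=\frac1{|\log s|}\quad\text{if }a=1.
\]

\begin{theorem}\label{T:euc}
Let $p>2$ and $1\le a<p-1$. There exists $g\in\mathscr S$ such that, for $0<r\le1/2$,
\[
\om(r)\ge c\,|\log r|^{-1/\kappa}\quad\text{if }a>1,\qquad\om(r)\ge\exp\big(-C\sqrt{|\log r|}\,\big)\quad\text{if }a=1.
\]
\end{theorem}

Our first lemma says that each side is an almost isolated linear system. This is where the hypothesis $a\ge1$ is decisive.

\begin{lemma}\label{L:flux}
Let $g\in\mathscr S$ with $0<\om=\om(1)\le1/4$, and set $\ell=\inf g/\tau$, $u=g-\ell\tau$. For every $\vf\in C_0^\infty(E_1)$ which is even in $\xi$,
\begin{equation}\label{flux}
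\Big|\int_{\pm\xi>0}u\,L\vf\,|\xi|^a\Big|\le C_\vf\,\om\,\Theta(\om).
\end{equation}
Consequently, for every $\theta\in(0,1)$,
\begin{equation}\label{jump}
|j(\theta)-j(1)|\le C_\theta\,\om\,\Theta(\om).
\end{equation}
\end{lemma}

\begin{proof}
By symmetry we may work in $\xi>0$. Constants are allowed to depend on $\vf$. We have $|u|\le C\om$ and $\dv(\xi^a\mathscr B(\nabla u))=0$.

For $\om\le s\le1$ let $S_s=\{s\le\xi\le2s\}\cap\supp\vf$. Choose a cut-off $\psi$ equal to one on $S_s$, supported in $\{s/2<\xi<4s\}\cap E_1$, with $|\nabla\psi|\le C/s$. Testing with $u\psi^p$, and using \eqref{B} and Young's inequality, we obtain
\begin{equation}\label{strip}
\int_{S_s}(|\nabla u|^2+|\nabla u|^p)\le Cs\Big(\frac{\om^2}{s^2}+\frac{\om^p}{s^p}\Big)\le C\frac{\om^2}s.
\end{equation}
Next, test with $\Phi=\chi(\xi)\vf$, where $0\le\chi\le1$ is smooth and vanishes for $\xi\le\om$. By the last inequality in \eqref{B}, an integration by parts, and \eqref{strip},
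\begin{equation}\label{sum}
\Big|\int_{\xi>0} u\,L\Phi\,\xi^a\Big|\le C\sum_s s^{a-1}\om^2\sup_{S_s}|\nabla\Phi|,
\end{equation}
where $s$ runs over the numbers $2^i\om\le1$, $i\ge0$. Since $\vf$ is even in $\xi$, the function $L\vf$ is bounded, and so
\begin{equation}\label{cut}
\Big|\int_{\xi>0}u\,(L\Phi-L\vf)\,\xi^a\Big|\le C\om\int_0^1\big(|L\chi|+|\chi'|+1-\chi\big)\xi^a\,d\xi.
\end{equation}

If $a>1$, we take $\chi=\chi_0(\xi/\om)$, equal to one for $\xi\ge2\om$. The right-hand sides of \eqref{sum} and \eqref{cut} are then at most $C(\om^a+\om^2)$.

If $a=1$, we take $\chi=\chi_0(\log\xi/\log\om)$, equal to one for $\xi\ge\sqrt\om$. Then $|\chi'|\le C/(\xi|\log\om|)$ and $|L\chi|\le C/(\xi\log\om)^2$, and both right-hand sides are at most $C\om/|\log\om|$. This proves \eqref{flux}.

Finally, the definition of $q_+$ gives
\[
q_+(\theta)-q_+(1)=\int_{\xi>0}u\,\tau\,b(\varrho)\,\xi^a,
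\]
for a fixed $b\in C_0^\infty((0,1))$ with $\int_0^1b(\varrho)\varrho^{a+3}d\varrho=0$. The latter condition implies that the equation $h''+(a+3)h'/\varrho=b$ has a solution which is constant near $0$ and vanishes near $1$. Then $\vf=\tau h(\varrho)$ is admissible in \eqref{flux}, and $L\vf=\tau b$. The same argument applies to $q_-$, and \eqref{jump} follows.
\end{proof}

The second lemma says that, at a smaller scale, most of the remaining oscillation is accounted for by the jump.

\begin{lemma}\label{L:contr}
There exist $\theta,\om_0\in(0,1/4)$ such that, if $g\in\mathscr S$ and $\om(1)\le\om_0$, then
\[
\om(\theta)\le|j(1)|+\tfrac13\,\om(1).
\]
\end{lemma}

\begin{proof}
Fix $\theta\le1/6$ so that the bound $C\varrho^2$ in Lemma \ref{L:lin} is at most $1/32$ in $E_{3\theta}$. Suppose that the conclusion fails for a sequence $g_i\in\mathscr S$ whose oscillations $\om_i=\om(1)>0$ tend to zero. Write $g_i=\ell_i\tau+\om_iw_i$, with $0\le w_i/\tau\le1$.

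By Theorem C(iii), on compact subsets of $E_1\cap\{\xi\ne0\}$ the functions $g_i$ are bounded in $C^{1,\alpha}$, and hence $\nabla g_i-\ell_i\mathbf e\to0$ uniformly. There $w_i$ solves a linear, uniformly elliptic equation in divergence form with uniformly H\"older coefficients. By the Schauder estimates a subsequence of $w_i$ converges in $C^1_{\mathrm{loc}}(E_1\cap\{\xi\ne0\})$ to a function $V$. As the $w_i$ are odd in $\tau$, also $w_i/\tau\to V/\tau$ locally uniformly off the axis.

By \eqref{flux}, Lemma \ref{L:lin} applies to $V$ on each side. With $q_\pm=q_\pm[V](1)\in[0,1]$, we obtain $|V/\tau-q_\pm|\le1/32$ in $E_{3\theta}\cap\{\pm\xi>0\}$. Moreover, the jumps $j_i(1)$ of $g_i$ satisfy $j_i(1)/\om_i\to q_+-q_-$. Set
\[
\overline q=\max\{q_+,q_-\}+\tfrac1{16},\qquad\underline q=\min\{q_+,q_-\}-\tfrac1{16}.
\]
For each fixed $d\in(0,\theta)$ and large $i$, we have $\underline q\le w_i/\tau\le\overline q$ in $E_{3\theta}\cap\{|\xi|\ge d\}$.

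It remains to control the strip $|\xi|<d$. Let $H=2\theta\sqrt{p-1}$ and $R=\{|\xi|<d,\ 0<\tau<H\}$, whose closure lies in $E_{3\theta}$. Put
\[
\phi=2H\cos(\xi/d)\,\frac{\sinh(\lambda\tau)}{\sinh(\lambda H)},\qquad\lambda=\frac1{d\sqrt{2(p-1)}}.
\]
Then $L\phi\le-\phi/(2d^2)\le-c_d\,\tau$ in $R$, and $\phi>H$ on the top side of $R$. Consider
\[
\mathscr Ng=\Delta g+(p-2)\frac{\langle D^2g\,\nabla g,\nabla g\rangle}{|\nabla g|^2}+\frac a\xi\,g_\xi,
\]
which has the sign of the left-hand side of \eqref{euc}. For $\ell\in[\frac12,3]$ and small $|s|$, the function $\mathscr N(\ell\tau+s\phi)$ is smooth in $(\xi,\tau,\ell,s)$, because $\phi$ is even in $\xi$. It is also odd in $\tau$, and therefore it equals $sL\phi+O(s^2\tau)$ in $R$.

Thus, for large $i$, the function $\ell_i\tau+\om_i(\overline q\tau+\phi)$ is a supersolution of \eqref{euc} in $R$, and $\ell_i\tau+\om_i(\underline q\tau-\phi)$ is a subsolution. This holds across the axis as well, since the corresponding vector fields $|\xi|^a\A(\nabla\,\cdot)$ are continuous and vanish there. The two functions enclose $g_i$ on $\p R$, so by comparison
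\[
\underline q\,\tau-\phi\le w_i\le\overline q\,\tau+\phi\qquad\text{in }R.
\]
In $E_\theta$ we have $\tau\le H/2$, and there $\phi/\tau\le2/\cosh(\lambda H/2)\le1/16$ if $d$ is small. Hence the oscillation of $w_i/\tau$ in $E_\theta$ is at most $|q_+-q_-|+\frac14$ for large $i$. This contradicts the choice of $g_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:euc}]
We first find $g\in\mathscr S$ whose jump is comparable with its oscillation. Let $\sigma>0$ be small. Since $a\ge1$, a logarithmic cut-off provides a smooth function $0\le h(\xi)\le1$ with $h=0$ for $\xi\le0$, $h=1$ for $\xi\ge\sigma$, and $\int|\xi|^a(h')^2d\xi\le\sigma$. For small $\ve>0$ let $g$ solve \eqref{euc} in $E_1$ with boundary values $g_0=(1+\ve h)\tau$. By uniqueness $g$ is odd in $\tau$, and by comparison $\tau\le g\le(1+\ve)\tau$ for $\tau>0$. Thus $g\in\mathscr S$ and $\om(1)\le\ve$.

The vector field $|\xi|^a\A((1+\ve h)\mathbf e)$ is vertical and independent of $\tau$, hence divergence free. If $\ve\sup|h'|\le1$, it differs from $|\xi|^a\A(\nabla g_0)$ by at most $C\ve|\xi|^a|h'|$. Since $|\nabla g_0|\ge1$, testing the equation with $g-g_0$ gives
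\begin{align*}
c\int|\xi|^a|\nabla(g-g_0)|^2&\le\int|\xi|^a\langle\A(\nabla g)-\A(\nabla g_0),\nabla(g-g_0)\rangle\\
&\le C\ve\int|\xi|^a|h'|\,|\nabla(g-g_0)|.
\end{align*}
By the Poincar\'e inequality on vertical segments, $\int|\xi|^a(g-g_0)^2\le C\ve^2\sigma$. The jump of $g_0$ at scale one is at least $\ve(1-C\sigma)$, and so $j(1)\ge\ve(1-C\sqrt\sigma)$. Fixing $\sigma$ small, we obtain $j(1)\ge\ve/2$.

Now set $\om_i=\om(\theta^i)\le\ve$ and $j_i=j(\theta^i)$. We claim that, if $\ve$ is small enough, then for all $i\ge0$
\begin{equation}\label{cone}
0<\om_i\le2j_i,\qquad j_{i+1}\ge j_i\big(1-2C_\theta\Theta(2j_i)\big).
\end{equation}
The first statement holds for $i=0$. If it holds for some $i$, then the second follows from \eqref{jump} after rescaling. In particular $j_{i+1}\ge\frac56j_i$, provided $2C_\theta\Theta(2\ve)\le\frac16$. If also $\ve\le\om_0$, Lemma \ref{L:contr} gives
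\[
0<j_{i+1}\le\om_{i+1}\le j_i+\tfrac13\om_i\le\tfrac53j_i\le2j_{i+1},
\]
which closes the induction.

If $a>1$, then \eqref{cone} yields $j_{i+1}^{-\kappa}\le j_i^{-\kappa}+C$, so that $j_i\ge c(i+1)^{-1/\kappa}$. If $a=1$, it yields $|\log j_{i+1}|^2\le|\log j_i|^2+C$, so that $j_i\ge\exp(-C\sqrt{i+1})$. Since $\om_i\ge j_i$ and $\om$ is non-decreasing, the theorem follows.
\end{proof}

\section{Proof of Theorem \ref{T:neg}}\label{S:neg}

\begin{proof}[Proof of Theorem \ref{T:neg}]
For $p\ge3$ the exponent $a=(p-1)/2$ satisfies $1\le a<p-1$, and $\kappa=\min\{(p-3)/2,1\}$. Let $g$ be given by Theorem \ref{T:euc}, and let $f=g(\xi,\tau)$. By Proposition \ref{P:lift} and Theorem C(iii), $f$ is $p$-harmonic near the identity and $C^1$ off $\{y=0\}$.

The image of $B_r\cap\{x=0\}$ under \eqref{var} contains $E_{cr^2}$. This gives the second inequality in \eqref{rate}. At a point $(z,t)\in B_r$ with $y\ne0$ and $\tau>0$, the number $f/\tau$ is the average of $Tf$ on the vertical segment from $(z,xy/2)$ to $(z,t)$, which lies in $B_r\setminus\{y=0\}$. Since $f/\tau$ is continuous in $\{\tau>0\}$, the first inequality follows.
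\end{proof}

\begin{proof}[Proof of Proposition \ref{P:other}]
(i) Let $\pi:\mathbb G\to\He$ be the homomorphism. After composing with an automorphism of $\He$, we may choose an orthonormal basis of the first layer of $\mathbb G$ which is mapped to $X,Y,0,\dots,0$. Integrating test functions along the fibres of $\pi$ shows that $f\circ\pi$ is $p$-harmonic, with $f$ as in Theorem \ref{T:neg}. As $\pi$ is a smooth submersion, $f\circ\pi$ is not $C^{1,\gamma}$.

(ii) In suitable polynomial coordinates the generators are
\[
X=\p_x+\sum_{i=1}^n\frac{y^i}{i!}\,\p_{\tau_i},\qquad Y=\p_y.
\]
For $f=g(\xi,\tau_n)$, with $\xi=y|y|^n/(n+1)!$, we have $|\nh f|=|y|^n|\nabla g|/n!$. The proof of Proposition \ref{P:lift} then applies with $a=n(p-1)/(n+1)$. The condition $a\ge1$ is equivalent to $p\ge2+1/n$, and we conclude by Theorem \ref{T:euc} as before.
\end{proof}

\section{An integral identity}\label{S:id}

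We turn to Theorem \ref{T:pos}. The case $p=2$ is classical, so from now on $2<p<3$, and constants depend only on $p$. Until the last proof of Section \ref{S:pos}, a \emph{solution} is a solution of \eqref{eq} for some $\delta>0$, and is therefore smooth. The class of solutions is invariant under left translations, the dilations $(z,t)\mapsto(\lambda z,\lambda^2t)$, and multiplication by non-zero constants. We write
\[
F=\nh f,\qquad v=Tf,\qquad w=U^{p-2},\qquad W=(1+U^2)^{1/2},\qquad\mu=W^{p-2},
\]
and we denote by $D$ the matrix with rows $XF$ and $YF$. Differentiating \eqref{eq} in $t$ gives
\begin{equation}\label{lin}
\dv_H(A\nh v)=0,\qquad A=w\Big(I+(p-2)\frac{F\otimes F}{U^2}\Big),\qquad wI\le A\le2wI.
\end{equation}
Hence every affine function $h$ of $v$ satisfies, for $\chi\in C_0^\infty$, the Caccioppoli inequality
\begin{equation}\label{cacc}
\int_{\{h>0\}}w|\nh h|^2\chi^2\le C\int w\,h_+^2|\nh\chi|^2.
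\end{equation}

For $G=(G_1,G_2)$ let $\curl G=XG_2-YG_1$ and $G\wedge G'=G_1G_2'-G_2G_1'$. Then $\curl\nh\phi=T\phi$, and in particular $\curl F=v$. At a given point, take a positively oriented orthonormal frame of $\R^2$ whose first vector is $F/|F|$, or any such frame if $F=0$. In this frame, \eqref{eq} and $\curl F=v$ give
\begin{equation}\label{D}
D=\begin{pmatrix}s&b+v\\ b&-ms\end{pmatrix},\qquad m=1+(p-2)\frac{|F|^2}{U^2}\in[1,2],\qquad\nh U=\frac{|F|}U\,(s,b),
\end{equation}
for some numbers $s,b$.

\begin{lemma}\label{L:id}
Let $k=k(U)$ be smooth and positive, and set $\sigma=k'|F|^2/(kU)$. Then
\begin{equation}\label{id}
\curl\big(k\,(vF-F_1\nh F_2+F_2\nh F_1)\big)=k\mathscr Q-2k\,F\wedge\nh v,
\end{equation}
where $\mathscr Q=(2+\sigma)ms^2+(1+\sigma)b^2+(b+v)^2$. Consequently, for $\psi\in C_0^\infty$,
\begin{equation}\label{id2}
\int k\mathscr Q\psi^2\le2\int kU|\nh v|\psi^2+C\int kU|D||\psi||\nh\psi|.
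\end{equation}
\end{lemma}

\begin{proof}
By \eqref{D} we have $\nh k\wedge F=-\sigma kb$. Therefore
\[
\curl(kvF)=kv^2-\sigma kbv-k\,F\wedge\nh v.
\]
Since $\nh F_1\wedge\nh F_2=\det D$, $TF=\nh v$ and $U\nh U=F_1\nh F_1+F_2\nh F_2$, we also have
\[
\curl\big(k(F_1\nh F_2-F_2\nh F_1)\big)=(2+\sigma)k\det D+k\,F\wedge\nh v.
\]
Subtracting, and using $-\det D=ms^2+b^2+bv$, we obtain \eqref{id}. To reach \eqref{id2}, multiply by $\psi^2$, integrate by parts, and note that $|v|\le\sqrt2|D|$.
\end{proof}

For $\psi\in C_0^\infty$ we define
\[
\E(\psi)=\int\big(w|\nh\psi|^2+w|\nh v|^2\psi^2+\mu\psi^2\big).
\]

\begin{proposition}\label{P:hardy}
Let $\psi\in C_0^\infty$. If $|v|\le1$ on $\supp\psi$, then
\begin{equation}\label{ha}
\int\frac{|\nh\mu|^2}\mu\,\psi^2\le C\E(\psi).
\end{equation}
If $\frac18\le|v|\le1$ on $\supp\psi$, then also
\begin{equation}\label{hb}
\int\frac{\mu^2}w\,\psi^2\le C\E(\psi).
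\end{equation}
\end{proposition}

\begin{proof}
We use Lemma \ref{L:id} with the two choices
\[
k=W^{p-4}\qquad\text{and}\qquad k=U^{2-p}W^{2p-6}.
\]
For both of them $p-4\le\sigma\le0$ and $kU^2\le w$. By Young's inequality, \eqref{id2} gives for every $\ve>0$
\begin{equation}\label{young}
\int k\mathscr Q\psi^2\le\ve\int k(|D|^2+1)\psi^2+C_\ve\E(\psi).
\end{equation}
Since $\mathscr Q=(2+\sigma)(ms^2+b^2)+2bv+v^2$ and $2+\sigma\ge p-2>0$, we always have
\begin{equation}\label{Q}
\mathscr Q\ge c|D|^2-Cv^2.
\end{equation}
For the first choice $k\le\mu$, and so \eqref{young} and \eqref{Q} yield $\int W^{p-4}|D|^2\psi^2\le C\E(\psi)$. As $|\nh\mu|\le CW^{p-3}|D|$, this proves \eqref{ha}.

For the second choice,
\[
\sigma=\Big(2-p-2(3-p)\frac{U^2}{W^2}\Big)\frac{|F|^2}{U^2}.
\]
Where $U\le\frac12$ we have $1+\sigma\ge(3-p)/2>0$, and hence $\mathscr Q\ge c|D|^2$. Where $U\ge\frac12$ we use \eqref{Q} and $k\le C\mu$. Thus $k\mathscr Q\ge ck|D|^2-C\mu$ on $\supp\psi$. There $|D|^2\ge v^2/2\ge1/128$, so the first term on the right of \eqref{young} can be absorbed, and we find $\int k\psi^2\le C\E(\psi)$. Finally, $\mu^2/w=kW^2$ is at most $2k$ where $U\le1$, and at most $C\mu$ where $U\ge1$. This proves \eqref{hb}.
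\end{proof}

\section{Proof of Theorem \ref{T:pos}}\label{S:pos}

We call a solution in $B_{12}$ \emph{admissible} if $\sup_{B_{12}}|v|=1$, if $M=\sup_{B_{12}}U$ is finite, and if
\[
\text{either}\quad M\le1\qquad\text{or}\qquad\sup_{B_1}U\ge12^{-3}M.
\]
No upper bound on $M$ is assumed. When $M$ is large the solution is close to a function of $z$ alone, and the next lemma uses the planar theory to deal with that case.

\begin{lemma}\label{L:neg}
There exists $\nu>0$ such that every admissible solution satisfies
\[
\int_{B_2}(\bar\mu/\mu)^\nu\le C,\qquad\text{where }\bar\mu=(1+M)^{p-2}.
\]
\end{lemma}

\begin{proof}
Since $\mu\ge1$, we may assume that $\ve=1/M$ is smaller than a constant depending on $p$. We divide $f$ and $\delta$ by $M$, so that now $U\le1$, $|v|\le\ve$ and $\sup_{B_1}U\ge12^{-3}$. It suffices to prove that
\begin{equation}\label{level}
|\{U+\ve<\lambda\}\cap B_2|\le C\lambda^{c},\qquad0<\lambda<1.
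\end{equation}
This is clear if $\delta\ge12^{-3}/2$. We may thus assume that $\sup_{B_1}|F|\ge12^{-3}/2$. Let $\mathcal D_r=\{|z|<r\}\subset\R^2$ and $f_0(z)=f(z,0)$.

\emph{Step 1: planar approximation.} In $B_6$ we have $|f-f_0|\le C\ve$ and $|\nabla_zf-F|\le C\ve$. By Theorem A, $F$ is uniformly H\"older continuous there, with Euclidean exponent $\alpha/2$. Comparing the difference quotients of $f$ and $f_0$ in $z$, with step $\sqrt\ve$, we obtain
\begin{equation}\label{close}
|F(z,t)-\nabla f_0(z)|\le C\ve^{\alpha/4}\qquad\text{in }B_5.
\end{equation}
Put $\A_\delta(\eta)=(\delta^2+|\eta|^2)^{(p-2)/2}\eta$. We test \eqref{eq} with $\vf(z)\chi(t)$, where $\vf\in W_0^{1,p}(\mathcal D_5)$ and $\chi\in C_0^\infty((-1,1))$ has integral one. By \eqref{close} and $\int\chi'=0$,
\[
\Big|\int_{\mathcal D_5}\langle\A_\delta(\nabla f_0),\nabla\vf\rangle\Big|\le C\ve^{\alpha/4}\|\nabla\vf\|_{L^p}.
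\]
Let $\bar f$ solve $\dv\A_\delta(\nabla\bar f)=0$ in $\mathcal D_5$, with boundary values $f_0$. Taking $\vf=f_0-\bar f$, and using the monotonicity of $\A_\delta$ and \eqref{close}, we find
\begin{equation}\label{Lp}
\|F-\nabla\bar f\|_{L^p(B_5)}\le C\ve^{c_1},\qquad c_1=\frac\alpha{4(p-1)}.
\end{equation}
Theorem A, applied to $\bar f$ as a function on $\He$, gives $|\nabla\bar f|\le C$ in $\mathcal D_4$. By its H\"older continuity, $|F|\ge c$ on a subset of $B_2$ of measure at least $c$. For small $\ve$, \eqref{Lp} then implies $\sup_{\mathcal D_2}|\nabla\bar f|\ge c$.

\emph{Step 2: small values of the planar gradient.} By Theorem E we can write $\bar f_x-i\bar f_y=\Psi\circ\Xi$ in $\mathcal D_4$. Here $\Psi$ is holomorphic, and $\Xi$ is a homeomorphism of $\mathcal D_4$ such that $\Xi$ and $\Xi^{-1}$ are uniformly H\"older continuous. In particular $\Xi(\mathcal D_2)\subset\mathcal D_{r_0}$, for some $r_0<4$ depending only on $p$.

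We have $|\Psi|\le C$ and $\sup_{\mathcal D_{r_0}}|\Psi|\ge c$. By Jensen's formula, $\Psi$ has at most $C$ zeros $z_1,\dots,z_N$ in $\mathcal D_{(r_0+4)/2}$. Dividing them out and applying Harnack's inequality to the logarithm of the modulus, we get $|\Psi(z)|\ge c\prod_i|z-z_i|$ in $\mathcal D_{r_0}$. For small $\lambda$, the set $\{|\Psi|<\lambda\}\cap\mathcal D_{r_0}$ is therefore covered by at most $C$ discs of radius $C\lambda^{c}$. The H\"older continuity of $\Xi^{-1}$ now gives
\[
|\{|\nabla\bar f|<\lambda\}\cap\mathcal D_2|\le C\lambda^{c_2}\qquad\text{for all }\lambda>0.
\]

\emph{Step 3: conclusion.} The set in \eqref{level} is empty if $\lambda\le\ve$. If $\ve<\lambda<1$, put $\lambda'=\lambda^{c_1/2}\ge\lambda$. By Step 2 and \eqref{Lp},
\[
|\{U<\lambda'\}\cap B_2|\le C(\lambda')^{c_2}+C(\lambda')^{-p}\ve^{c_1p}\le C\lambda^{c_1c_2/2}+C\lambda^{c_1p/2}.
\]
This proves \eqref{level}.
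\end{proof}

\begin{lemma}\label{L:DG}
There exists $\sigma_0>0$ with the following property. Let $f$ be admissible, and let $\hat v=\lambda_1v+\lambda_2$, with $|\lambda_1|\ge1$. Assume that $\hat v\le7$ in $B_{12}$, and that $|v|\ge\frac18$ wherever $0\le\hat v\le1$. If $|\{\hat v>0\}\cap B_2|\le\sigma_0$, then $\hat v\le1$ in $B_1$.
\end{lemma}

\begin{proof}
For $n\ge0$ set
\[
r_n=1+2^{-n},\qquad\ell_n=1-2^{-n},\qquad S_n=\{\hat v>\ell_n\}\cap B_{r_n},\qquad I_n=\int_{S_n}\mu.
\]
We write $C_n$ for quantities bounded by $C^{n+1}$. Choose cut-offs $\chi,\tilde\chi$ supported in $B_{(r_n+r_{n+1})/2}$, with $\chi=1$ on $B_{r_{n+1}}$ and $\tilde\chi=1$ on $\supp\chi$. Choose smooth $h,\tilde h:\R\to[0,1]$ such that $h=0$ on $(-\infty,\ell_n]$, $h=1$ on $[\ell_{n+1},\infty)$, $\tilde h$ is supported in $(\ell_n,\ell_{n+1})$, and $\tilde h=1$ on $\supp h'$. All their first derivatives can be taken bounded by $C_n$. Let $\phi=h(\hat v)\chi$ and $\psi=\tilde h(\hat v)\tilde\chi$.

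Since $w\le\mu$ and $|\nh v|\le|\nh\hat v|$, inequality \eqref{cacc} gives
\[
\int_{S_n\cap\,\supp\tilde\chi}w|\nh\hat v|^2\le C_nI_n,\qquad\E(\phi)+\E(\psi)\le C_nI_n.
\]
On $\supp\psi$ we have $|v|\ge\frac18$. Applying \eqref{ha} to $\phi$ and \eqref{hb} to $\psi$, we obtain
\begin{align*}
\int|\nh(\mu\phi)|&\le\int|\nh\mu|\,\phi+C_nI_n+C_n\int\mu\psi|\nh\hat v|\\
&\le\Big(I_n\int\frac{|\nh\mu|^2}\mu\phi^2\Big)^{1/2}+C_nI_n+C_n\Big(I_n\int\frac{\mu^2}w\psi^2\Big)^{1/2}\le C_nI_n.
\end{align*}
By the Sobolev inequality, $\|\mu\|_{L^{4/3}(S_{n+1})}\le C_nI_n$. Put $J_n=I_n/\bar\mu$ and $\vartheta=(3+3\nu)/(4+3\nu)$. H\"older's inequality and Lemma \ref{L:neg} give
\[
J_{n+1}\le\Big(\int_{S_{n+1}}(\mu/\bar\mu)^{4/3}\Big)^{\vartheta}\Big(\int_{B_2}(\bar\mu/\mu)^\nu\Big)^{1-\vartheta}\le C_nJ_n^{4\vartheta/3}.
\]
Since $4\vartheta/3>1$ and $J_0\le\sigma_0$, we have $J_n\to0$ if $\sigma_0$ is small enough. This is the desired conclusion.
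\end{proof}

\begin{lemma}\label{L:sup}
Every solution in a neighbourhood of $\overline{B_{2r}}$ satisfies
\[
\sup_{B_r}|v|\le\frac Cr\sup_{B_{2r}}U.
\]
\end{lemma}

\begin{proof}
By scaling we may assume that $2r=1$ and $U\le1$. Let $\Lambda>0$ be the maximum of $(1-\|\zeta\|)|v(\zeta)|$ in $\overline{B_1}$, attained at $\zeta_0$. We must bound $\Lambda$. With $s=(1-\|\zeta_0\|)/2$, we have $|v|\le2|v(\zeta_0)|$ in $\zeta_0\circ B_s$. Rescale this ball to $B_{12}$, and normalise so that $\sup_{B_{12}}|v|=1$. The new solution has $|v(0)|\ge\frac12$ and $M\le24/\Lambda$, and it is admissible if $\Lambda\ge24$.

Let $\chi$ be a cut-off in $B_3$, equal to one on $B_2$. Using $v=\curl F$, then $U^2/w\le M^{4-p}$ and \eqref{cacc}, we get
\[
\int v^2\chi^2=\int F\wedge\nh(v\chi^2)\le CM^{\frac{4-p}2}\Big(\int w|\nh v|^2\chi^2\Big)^{1/2}+CM\le CM.
\]
If $\Lambda$ is larger than a constant depending on $p$, Lemma \ref{L:DG} thus applies to $\hat v=\pm8v-1$. It gives $|v|\le\frac14$ in $B_1$, a contradiction.
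\end{proof}

\begin{lemma}\label{L:osc}
There exists $\lambda_0\in(0,1)$ such that every admissible solution satisfies
\[
\osc_{B_1}v\le\lambda_0\osc_{B_{12}}v.
\]
\end{lemma}

\begin{proof}
Replacing $f$ with $-f$ if necessary, we assume that $\sup_{B_{12}}v=1$. We may also assume that $o=\osc_{B_{12}}v\in(0,2]$. Let $h=(1-v)/o$, which takes values in $[0,1]$. We claim that, for some $\ve\in(0,\frac18)$ depending only on $p$,
\begin{equation}\label{alt}
\text{either}\quad|\{h<\ve\}\cap B_2|\le\sigma_0\qquad\text{or}\qquad|\{h>\tfrac18\}\cap B_2|\le\sigma_0.
\end{equation}
Note that $v\ge\frac12$ wherever $h\le\frac14$. In the first case of \eqref{alt}, Lemma \ref{L:DG} with $\hat v=2(\ve-h)/\ve$ gives $h\ge\ve/2$ in $B_1$. In the second case, with $\hat v=8h-1$, it gives $h\le\frac14$ in $B_1$. The lemma then follows with $\lambda_0=1-\ve/2$.

Suppose that \eqref{alt} fails for admissible solutions $f_i$ and numbers $\ve_i\to0$. Passing to a subsequence, we have one of the following two cases.

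\emph{Case 1: $M_i$ is bounded.} Constants may now depend on this bound. We apply \eqref{hb} to the product of a cut-off equal to one on $B_{10}$ and a function of $v_i$ which equals one for $v_i\ge\frac12$ and vanishes for $v_i\le\frac14$. Together with \eqref{cacc}, this gives
\[
\int_{B_{10}\cap\{v_i\ge1/2\}}w_i^{-1}\le C.
\]
Testing \eqref{lin} with $\chi^2/(h_i+\ve_i)$, where $\chi$ is a cut-off, we also get
\[
\int_{B_{10}}w_i|\nh\log(h_i+\ve_i)|^2\le C.
\]
By the Cauchy--Schwarz inequality, the function $\phi_i=\log(\min\{h_i,\frac18\}+\ve_i)$ satisfies $\int_{B_{10}}|\nh\phi_i|\le C$. However, $\phi_i\le\log(2\ve_i)$ on one subset of $B_2$ of measure larger than $\sigma_0$, and $\phi_i\ge\log\frac18$ on another. For large $i$ this contradicts the Poincar\'e inequality.

\emph{Case 2: $M_i\to\infty$.} By Theorem A, along a subsequence the functions $(f_i-f_i(0))/M_i$ and their horizontal gradients converge locally uniformly in $B_{12}$, and $\delta_i/M_i\to\delta_\infty\ge0$. The limit is independent of $t$, and it solves the planar equation with parameter $\delta_\infty$. Moreover $U_\infty=\lim U_i/M_i$ is not identically zero, by admissibility.

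By Theorem E, the zero set $Z$ of $U_\infty$ is a locally finite union of vertical segments, so $B_{12}\setminus Z$ is connected. On its compact subsets the matrices $A_i/M_i^{p-2}$ in \eqref{lin} are uniformly elliptic for large $i$. Choose a compact set $K\subset B_2\setminus Z$ with $|B_2\setminus K|<\sigma_0$. It meets both $\{h_i<\ve_i\}$ and $\{h_i>\frac18\}$. Harnack's inequality gives $\frac18\le\sup_Kh_i\le C_K\inf_Kh_i\le C_K\ve_i$, which is false for large $i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:pos}]
Let first $f$ be a solution in a neighbourhood of $\overline{B_{2r}}$, with $\delta>0$. Put $r_i=12^{-i}r$ and $N_i=\sup_{B_{r_i}}U$. Call the index $i$ \emph{good} if $N_{i+1}\ge12^{-3}N_i$. For such an index, either $v\equiv0$ in $B_{r_i}$, or $f$ becomes admissible after we rescale $B_{r_i}$ to $B_{12}$ and normalise. In both cases, by Lemma \ref{L:osc},
\[
\osc_{B_{r_{i+1}}}v\le\lambda_0\osc_{B_{r_i}}v.
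\]
If at least half of the indices $0,\dots,n-1$ are good, then
\[
\osc_{B_{r_n}}v\le2\lambda_0^{n/2}\sup_{B_r}|v|.
\]
Otherwise $N_n\le12^{-3n/2}N_0$, and Lemma \ref{L:sup} gives
\[
\sup_{B_{r_{n+1}}}|v|\le C\frac{N_n}{r_n}\le C\,12^{-n/2}\,\frac{N_0}r.
\]
Using Lemma \ref{L:sup} once more, we conclude that, for some $\gamma\in(0,1)$ and all $0<s\le r$,
\begin{equation}\label{apriori}
\sup_{B_r}|v|+\Big(\frac rs\Big)^\gamma\osc_{B_s}v\le\frac Cr\sup_{B_{2r}}U.
\end{equation}

Now let $f$ be $p$-harmonic in $B_{4r}$. We may assume that the right-hand side of \eqref{est} is finite, so that $f\in W^{1,p}_H(B_{4r})$. Let $f_\delta$ solve \eqref{eq} in $B_{4r}$ with the boundary values of $f$. By monotonicity, $f_\delta\to f$ in $W^{1,p}_H(B_{4r})$ as $\delta\to0$. By Theorem A and \eqref{apriori}, applied with arbitrary centres, the functions $Tf_\delta$ are locally uniformly bounded and equicontinuous. Hence they converge locally uniformly to $Tf$, and \eqref{est} follows. The last assertion is a consequence of Theorem A and of the formulas $\p_xf=Xf+\frac y2Tf$, $\p_yf=Yf-\frac x2Tf$.
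\end{proof}

\section{Appendix}\label{S:app}

We state here the known results which were used above, besides Theorem A and the linear Schauder theory.

For $0\le a<p-1$ the weight $|\xi|^a$ belongs to the Muckenhoupt class $A_p$, and it is therefore $p$-admissible. Parts (i) and (ii) of the next theorem are contained in \cite[Chapters 3, 6, 7 and 15]{HKM}, and part (iii) in \cite{To}.

\medskip

\noindent\textbf{Theorem C.} \emph{Let $1<p<\infty$ and $0\le a<p-1$.}
\begin{itemize}
\item[(i)] \emph{If $E\subset\R^2$ is a bounded convex open set and $g_0$ is Lipschitz, then \eqref{euc} has a unique weak solution $g$ with $g-g_0\in H^{1,p}_0(E;|\xi|^a)$. It is continuous in $\overline E$ and equals $g_0$ on $\p E$.}
\item[(ii)] \emph{If a weak subsolution and a weak supersolution in a bounded open set are continuous up to the boundary, and the former does not exceed the latter there, then the same inequality holds inside.}
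\item[(iii)] \emph{A bounded weak solution is locally $C^{1,\alpha}$ in $\{\xi\neq0\}$. On each compact subset of that part of its domain, the exponent and the norm are controlled in terms of $p$, $a$, the compact set, the domain and $\sup|g|$.}
\end{itemize}

\medskip

The next statement is taken from \cite{VSC}, \cite{J} and \cite{CDG}. For the Poincar\'e inequality we use that the Carnot--Carath\'eodory distance of $\zeta$ from the identity lies between $\|\zeta\|$ and $5\|\zeta\|$.

\medskip

\noindent\textbf{Theorem D.} \emph{In $\He$ one has $\|\phi\|_{L^{4/3}}\le C\|\nh\phi\|_{L^1}$ for compactly supported Lipschitz functions $\phi$, and
\[
\inf_{c\in\R}\int_{B_2}|\phi-c|\le C\int_{B_{10}}|\nh\phi|
\]
for all Lipschitz functions $\phi$. Let $K$ be a compact subset of a connected open set $\Omega$, and let $A$ be a measurable symmetric matrix with $\Lambda^{-1}I\le A\le\Lambda I$ in $\Omega$. Then the non-negative weak solutions of $\dv_H(A\nh h)=0$ in $\Omega$ satisfy $\sup_Kh\le C\inf_Kh$, with $C=C(K,\Omega,\Lambda)$.}

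\medskip

Finally, the complex gradient of a planar solution is quasiregular, see \cite{Ma} for $\delta=0$ and \cite[Chapter 12]{GT} for $\delta>0$. Combined with the Stoilow factorisation and Mori's theorem \cite{AIM}, this gives the following.

\medskip

\noindent\textbf{Theorem E.} \emph{Let $\delta\ge0$, and let $\bar f$ be a weak solution of
\[
\dv\big((\delta^2+|\nabla\bar f|^2)^{(p-2)/2}\nabla\bar f\big)=0
\]
in a disc $\mathcal D\subset\R^2$. Then $\bar f_x-i\bar f_y=\Psi\circ\Xi$, where $\Psi$ is holomorphic and $\Xi$ is a homeomorphism of $\mathcal D$ which fixes the centre. The maps $\Xi$ and $\Xi^{-1}$ are H\"older continuous in $\mathcal D$, with exponent and constant depending only on $p$ and the radius. In particular, either $\bar f$ is constant or its critical points are isolated.}

\begin{thebibliography}{99}

\bibitem{AB} N. Arcozzi \& A. Baldi, \emph{From Grushin to Heisenberg via an isoperimetric problem}. J. Math. Anal. Appl. 340 (2008), 165--174.

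\bibitem{AIM} K. Astala, T. Iwaniec \& G. Martin, \emph{Elliptic partial differential equations and quasiconformal mappings in the plane}. Princeton University Press, 2009.

\bibitem{C} L. Capogna, \emph{Regularity of quasi-linear equations in the Heisenberg group}. Comm. Pure Appl. Math. 50 (1997), 867--889.

\bibitem{CDG} L. Capogna, D. Danielli \& N. Garofalo, \emph{An embedding theorem and the Harnack inequality for nonlinear subelliptic equations}. Comm. Partial Differential Equations 18 (1993), 1765--1794.

\bibitem{CG} L. Capogna \& N. Garofalo, \emph{Boundary behavior of nonnegative solutions of subelliptic equations in NTA domains for Carnot--Carath\'eodory metrics}. J. Fourier Anal. Appl. 4 (1998), 403--432.

\bibitem{DS} L. Damascelli \& B. Sciunzi, \emph{Regularity, monotonicity and symmetry of positive solutions of $m$-Laplace equations}. J. Differential Equations 206 (2004), 483--515.

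\bibitem{DB} E. DiBenedetto, \emph{$C^{1+\alpha}$ local regularity of weak solutions of degenerate elliptic equations}. Nonlinear Anal. 7 (1983), 827--850.

\bibitem{Do} A. Domokos, \emph{Differentiability of solutions for the non-degenerate $p$-Laplacian in the Heisenberg group}. J. Differential Equations 204 (2004), 439--470.

\bibitem{GP} N. Garofalo \& N. C. Phuc, \emph{Boundary behavior of $p$-harmonic functions in the Heisenberg group}. Math. Ann. 351 (2011), 587--632.

\bibitem{GV} N. Garofalo \& D. Vassilev, \emph{Overdetermined problems in groups of Heisenberg type: conjectures and partial results}. ArXiv preprint, September 2023.

\bibitem{GT} D. Gilbarg \& N. S. Trudinger, \emph{Elliptic partial differential equations of second order}. Second edition, Springer, 1983.

\bibitem{HKM} J. Heinonen, T. Kilpel\"ainen \& O. Martio, \emph{Nonlinear potential theory of degenerate elliptic equations}. Oxford University Press, 1993.

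\bibitem{J} D. Jerison, \emph{The Poincar\'e inequality for vector fields satisfying H\"ormander's condition}. Duke Math. J. 53 (1986), 503--523.

\bibitem{KZZ} H. Koch, Y. R.-Y. Zhang \& Y. Zhou, \emph{An asymptotic sharp Sobolev regularity for planar infinity harmonic functions}. J. Math. Pures Appl. 132 (2019), 457--482.

\bibitem{LN} J. L. Lewis \& K. Nystr\"om, \emph{Boundary behavior and the Martin boundary problem for $p$ harmonic functions in Lipschitz domains}. Ann. of Math. (2) 172 (2010), 1907--1948.

\bibitem{LPZ} J. Liu, F. Peng \& Y. Zhou, \emph{$HW^{2,2}_{\mathrm{loc}}$-regularity for $p$-harmonic functions in Heisenberg groups}. Adv. Calc. Var. 16 (2023), 379--390.

\bibitem{Ma} J. J. Manfredi, \emph{$p$-harmonic functions in the plane}. Proc. Amer. Math. Soc. 103 (1988), 473--479.

\bibitem{MM} J. J. Manfredi \& G. Mingione, \emph{Regularity results for quasilinear elliptic equations in the Heisenberg group}. Math. Ann. 339 (2007), 485--544.

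\bibitem{MZZ} G. Mingione, A. Zatorska-Goldstein \& X. Zhong, \emph{Gradient regularity for elliptic equations in the Heisenberg group}. Adv. Math. 222 (2009), 62--129.

\bibitem{MoMo} R. Monti \& D. Morbidelli, \emph{Isoperimetric inequality in the Grushin plane}. J. Geom. Anal. 14 (2004), 355--368.

\bibitem{MZ} S. Mukherjee \& X. Zhong, \emph{$C^{1,\alpha}$-regularity for variational problems in the Heisenberg group}. Anal. PDE 14 (2021), 567--594.

\bibitem{N} K. Nystr\"om, \emph{$p$-harmonic functions in the Heisenberg group: boundary behaviour in domains well-approximated by non-characteristic hyperplanes}. Math. Ann. 357 (2013), 307--353.

\bibitem{R} D. Ricciotti, \emph{$p$-Laplace equation in the Heisenberg group: regularity of solutions}. SpringerBriefs in Mathematics, Springer, 2015.

\bibitem{To} P. Tolksdorf, \emph{Regularity for a more general class of quasilinear elliptic equations}. J. Differential Equations 51 (1984), 126--150.

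\bibitem{U} N. N. Ural'tseva, \emph{Degenerate quasilinear elliptic systems}. Zap. Nau\v cn. Sem. LOMI 7 (1968), 184--222.

\bibitem{VSC} N. Th. Varopoulos, L. Saloff-Coste \& T. Coulhon, \emph{Analysis and geometry on groups}. Cambridge University Press, 1992.

\bibitem{Z} X. Zhong, \emph{Regularity for variational problems in the Heisenberg group}. ArXiv:1711.03284.

\end{thebibliography}

\end{document}
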